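\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Solenoids and polygonal obstacles]{Decay estimates for the Schr\"odinger and wave equations with several Aharonov--Bohm solenoids and outside polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation
\[
iu_t+(\nabla+iA(x))^2u=0,\qquad u(0)=f,
\]
where $A$ is generated by finitely many Aharonov--Bohm solenoids with arbitrary positions and fluxes. The domain is the plane or the exterior of a non-trapping polygonal obstacle, with Dirichlet or Neumann conditions. We prove the free decay estimate
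\[
|u(t,x)|\le C|t|^{-1}\|f\|_{L^1}\qquad(t\ne0),
\]
with no weights and no loss of derivatives, together with its analogues for the wave and Klein--Gordon equations. These results are special cases of a theorem on flat surfaces with conical points.
\end{abstract}

\maketitle

\section{Introduction}

Among the decay properties of a dispersive flow, the $L^1\to L^\infty$ estimate is one of the strongest. It implies the Strichartz estimates \cite{KT}, and it is much less stable than they are under perturbations. For short range electric potentials it is well understood; see \cite{JSS}, and \cite{Schlag} for the plane.

Magnetic potentials are harder, since they perturb the equation at first order. D'Ancona and Fanelli \cite{DF} obtained pointwise decay for the wave and Dirac equations on $\R^3$ with weighted data. Their potentials are small and stay below the critical size $|x|^{-1}$, both at the origin and at infinity. An $L^1\to L^\infty$ bound for short range magnetic Schr\"odinger operators on $\R^3$ is due to Beceanu and Kwon \cite{BK}.

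The basic potential of critical size is that of an Aharonov--Bohm solenoid. For \emph{one} solenoid, the dispersive estimate was proved in \cite{FFFP} for the Schr\"odinger equation and in \cite{FZZ}, \cite{GYZZ} for the wave and Klein--Gordon equations. For \emph{one} corner, that is, on a flat cone, see \cite{CT}, \cite{Ford}, \cite{BFM}. All these works use separation of variables.

With two or more singular points the variables no longer separate, and a wave can be diffracted back and forth any number of times. For several solenoids, resolvent estimates and low energy expansions were obtained in \cite{Yang}, \cite{CDY}, and Strichartz estimates are the subject of the recent preprint \cite{YZ}. Outside non-trapping polygons, resolvent and Strichartz estimates were proved in \cite{BW}, \cite{BMW} under a non-collinearity assumption on the corners. To our knowledge the $L^1\to L^\infty$ estimate has remained open in both problems, already for two solenoids and for the exterior of a square. For smooth convex obstacles see \cite{IL}. Our purpose is to prove it in both problems.

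Given distinct points $p_1,\dots,p_m\in\R^2$ and real numbers $\alpha_1,\dots,\alpha_m$, let
\begin{equation}\label{eq.A}
A(x)=\sum_{k=1}^m\alpha_k\frac{(x-p_k)^\perp}{|x-p_k|^2},\qquad H=-(\nabla+iA(x))^2 .
\end{equation}
We take the Friedrichs extension of $H$ from $C_0^\infty(\R^2\setminus\{p_1,\dots,p_m\})$. Fix $\varphi\in C_0^\infty(1/2,2)$ with $\sum_{j\in\Z}\varphi(2^{-j}\lambda)=1$ for $\lambda>0$, and put $\varphi_j(\lambda)=\varphi(2^{-j}\lambda)$. The first result is the following.

\begin{theorem}\label{th.1}
For any positions and fluxes, the operator \eqref{eq.A} satisfies
\begin{align}
\|e^{-itH}f\|_{L^\infty}&\le C|t|^{-1}\|f\|_{L^1},\label{eq.S}\\
\|e^{it\sqrt H}\varphi_j(\sqrt H)f\|_{L^\infty}&\le C2^{2j}(1+2^j|t|)^{-1/2}\|f\|_{L^1},\label{eq.W}\\
\|e^{it\sqrt{1+H}}\varphi_j(\sqrt H)f\|_{L^\infty}&\le C(1+2^{2j})|t|^{-1}\|f\|_{L^1},\label{eq.KG}
\end{align}
for all $t\ne0$ and $j\in\Z$. The constant depends only on $H$ and $\varphi$.
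\end{theorem}

\begin{remark}
These are exactly the estimates of the free equations. Any number of solenoids may be aligned, and the total flux may be an integer. By taking a product with the free flow, \eqref{eq.S} gives the rate $|t|^{-3/2}$ for parallel straight solenoids in $\R^3$.
\end{remark}

The second result concerns obstacles. Let $\Omega\subset\R^2$ be the exterior of finitely many disjoint closed simple polygons. We consider billiard trajectories in $\overline\Omega$. At a corner, a trajectory may continue in either of the (at most two) directions obtained as limits of parallel trajectories that miss the corner. We call $\Omega$ \emph{non-trapping} if, for every disc, the trajectories contained in that disc have bounded length. The exterior of any star-shaped polygon is non-trapping; see Section \ref{sec.appl}.

\begin{theorem}\label{th.2}
Let $\Omega$ be non-trapping. Let $A$ be zero, or as in \eqref{eq.A} with no $p_k$ on $\partial\Omega$. Then the Dirichlet and Neumann realizations of $-(\nabla+iA)^2$ on $\Omega$, with the Friedrichs condition at the poles, satisfy \eqref{eq.S}, \eqref{eq.W} and \eqref{eq.KG}.
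\end{theorem}

\begin{remark}
By \cite{KT}, both theorems imply the global Strichartz estimates
\[
\|e^{-itH}f\|_{L^p_tL^q_x}\le C\|f\|_{L^2},\qquad \frac1p+\frac1q=\frac12,\quad p>2 .
\]
No condition on collinear corners or poles is needed.
\end{remark}

Both results follow from a geometric one. Let $X$ be a connected, oriented, complete surface which is flat outside a finite set $V$ of \emph{vertices}. Near each vertex, $X$ is a flat cone of some angle $\Theta>0$; the value $2\pi$ is allowed. We assume that $X$ is \emph{conic at infinity}: outside a compact set it is isometric to a region $\{r>r_0\}$ of a finite, nonempty disjoint union $Y$ of flat cones. Let $\mathcal L$ be a flat Hermitian line bundle over $X^\circ=X\setminus V$, and let $H$ be the Friedrichs extension of $\nabla^*\nabla$ from $C_0^\infty(X^\circ;\mathcal L)$. In Euclidean coordinates and a parallel unit frame, $H=-\Delta$.

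A \emph{segment} is a geodesic of positive length whose interior lies in $X^\circ$. The directions at a vertex form a circle of length $\Theta$. A \emph{geometric geodesic} is a concatenation of segments such that, at each vertex, the incoming and the outgoing ray are joined in this circle by an arc of length $\pi$. The arc may wind around the circle. We call $X$ \emph{non-trapping} if, for every compact set, the geometric geodesics contained in it have bounded length.

\begin{theorem}\label{th.3}
If $X$ is conic at infinity and non-trapping, then $H$ satisfies \eqref{eq.S}, \eqref{eq.W} and \eqref{eq.KG}.
\end{theorem}

The non-trapping assumption cannot be dropped, since a single closed geodesic in $X^\circ$ destroys \eqref{eq.S}; see Remark \ref{rem.trap}.

\begin{remark}
The scheme of the proof comes from \cite{DF}. There the flow is written by the spectral formula, the resolvent is constructed by a Neumann series in a space adapted to the first order perturbation, pointwise bounds are proved for the resolvent and its derivative in the energy, and decay follows by integration by parts. Our perturbation is neither small nor subcritical, so the Neumann series has to be set up differently. At high energy we expand in the number of diffractions. At bounded energy we rescale, and the perturbation becomes a first order commutator supported in a fixed annulus.

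The expansion in diffractions is not new. It is due to \v S\v tov\'\i\v cek \cite{St1}, \cite{St2} for solenoids, and it was applied to polygons in the physics literature \cite{BPS}, \cite{HT}. Double geometric diffraction is analyzed in \cite{FHH}. The main new point is Lemma \ref{lem.chain}, which bounds every term of the expansion uniformly in the end points, including all grazing configurations, and makes the series summable at large real energies. The parametrix in Lemma \ref{lem.cont} is a form of Vodev's resolvent identity \cite{Vodev}.
\end{remark}

\section{The operator and the geodesics}\label{sec.op}

Until Section \ref{sec.appl}, $X$ satisfies the assumptions of Theorem \ref{th.3}. After a dilation, we may assume that $X\setminus X_0=\{r>1\}\subset Y$, where $X_0$ is a compact set containing $V$ in its interior. We put $r=1$ on $X_0$. The bundle on $\{r>1\}$ extends to a flat bundle on $Y$ minus its tips, and $H_Y$ denotes the corresponding operator. We begin with two standard facts.

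\begin{proposition}\label{prop.heat}
We have $\|e^{-tH}\|_{L^2\to L^\infty}\le Ct^{-1/2}$ for $t>0$. Consequently $0$ is not an eigenvalue, and $(H+\kappa^2)^{-1}$ maps $L^2$ into $L^\infty$ for $\kappa>0$.
\end{proposition}

\begin{proof}
Each end is bi-Lipschitz equivalent to the exterior of a disc. Hence $\|f\|_{L^2(r>1)}\le C\|\nabla f\|_{L^1}$ for compactly supported scalar functions $f$ on $X$. The Sobolev--Poincar\'e inequality on the compact connected set $\{r\le2\}$ then gives $\|f\|_{L^2(X)}\le C\|\nabla f\|_{L^1(X)}$.

Applying this to $f^2$ and using H\"older's inequality, we obtain the Nash inequality $\|f\|_2^2\le C\|f\|_1\|\nabla f\|_2$. This implies the bound for the scalar Friedrichs Laplacian \cite[Section 2.4]{Davies}. The diamagnetic inequality $|e^{-tH}f|\le e^{t\Delta}|f|$ (see \cite{HSU}) transfers it to $H$.
\end{proof}

\begin{lemma}\label{lem.geo}
There are positive constants $\ell_*,\ell^*,N_0$ such that:
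\begin{itemize}
\item[(i)] a geometric geodesic from $y$ to $x$ has length at most $r(x)+r(y)+\ell^*$;
\item[(ii)] a segment between vertices has length in $[\ell_*,\ell^*]$, and a geometric geodesic meets $V$ at most $N_0$ times;
\item[(iii)] any two points of $X$ are joined by at most $N_0$ segments.
\end{itemize}
\end{lemma}

\begin{proof}
In the ends, $r^2$ has second derivative $2$ along geodesics. So a geodesic that leaves $X_0$ never returns, and (i), (ii) follow from non-trapping.

For (iii), cover $X^\circ$ by finitely many Euclidean charts, with finitely many changes of coordinates. Use thin sectors near the vertices and in the ends, and small discs elsewhere. A segment in a cone sweeps an angle less than $\pi$, and the part of any segment in $\{r\le2\}$ has bounded length. Therefore each segment can be cut into a bounded number of pieces, each lying in one chart. The sequence of charts and of changes of coordinates determines the position of the final point in the plane of the first chart. Hence it determines the segment.
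\end{proof}

\section{The limiting absorption principle}\label{sec.lap}

For $\Im\lambda>0$ we write
\[
R(\lambda)=(H-\lambda^2)^{-1},\qquad R_Y(\lambda)=(H_Y-\lambda^2)^{-1},
\]
so that $R(\lambda)^*=R(-\bar\lambda)$. The free kernel at distance $\ell$ is $G(\lambda\ell)$, where $G=\frac i4H_0^{(1)}$. In this section we extend $R(\lambda)$ to real $\lambda\neq0$.

\subsection{The diffraction series}

Let $\Gamma$ be the curve
\[
\sigma(s)=s+i\psi(s),\qquad \psi(s)=2\arctan\Big(\frac{\tanh(s/2)}{\sqrt3}\Big),\qquad s\in\R .
\]
Then $|\psi|<\pi/3$, the derivatives of $\psi$ are bounded, and
\begin{equation}\label{eq.Gamma}
\cosh\sigma-1=2\sinh^2(\sigma/2)=e^{i\pi/3}(\cosh s-\cos\psi).
\end{equation}
For functions on $\Gamma$, we write $\|\cdot\|_p$ for the norm of $L^p(ds)$ and $f'=df/d\sigma$. Transposes refer to the pairing $\int_\Gamma fg\,d\sigma$.

Let $\xi',\xi$ be two rays at a vertex of angle $\Theta$, each with a parallel unit frame of $\mathcal L$. The arcs $c$ from $\xi'$ to $\xi$ in the circle of directions have signed lengths $\vartheta_c$, counterclockwise being positive. These lengths form a coset of $\Theta\Z$. Parallel transport along $c$ is a number $P_c$ of modulus one. Define
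\begin{equation}\label{eq.B}
B_{\xi\xi'}(w)=-\sum_c\frac{P_c}{\pi^2+(w+i\vartheta_c)^2}.
\end{equation}
All poles of this function lie on the imaginary axis.

Let $P_\pm=P_c$ if there is an arc with $\vartheta_c=\pm\pi$, and $P_\pm=0$ otherwise. We call the pair $(\xi,\xi')$ \emph{diffractive} if $P_+=P_-=0$. Rotating $\xi$ by an angle $\phi$ replaces $B_{\xi\xi'}(w)$ by $B_{\xi\xi'}(w+i\phi)$. Put
\[
\B^\pm_{\xi\xi'}f(\sigma)=\lim_{\phi\to\pm0}\int_\Gamma B_{\xi\xi'}(\sigma-\tilde\sigma+i\phi)f(\tilde\sigma)\,d\tilde\sigma .
\]
The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem.S}
These limits exist strongly on $L^2(\Gamma)$, and
\begin{equation}\label{eq.plemelj}
S_{\xi\xi'}:=\B^+_{\xi\xi'}+P_-=\B^-_{\xi\xi'}+P_+ .
\end{equation}
Let $S$ be $S_{\xi\xi'}$ or its transpose, and let $f\in H^1(\Gamma)$. With $C$ independent of the vertex and of the pair,
\begin{equation}\label{eq.Sb}
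\|Sf\|_2\le C\|f\|_2,\qquad (Sf)'=Sf',\qquad \|Sf\|_\infty\le C(\|f\|_\infty+\|f'\|_\infty).
\end{equation}
If the pair is diffractive, then also
\begin{gather}
\|Sf\|_\infty+\|(Sf)'\|_\infty\le C_{\xi\xi'}\|f\|_1,\label{eq.Sd}\\
\int_0^\infty|B_{\xi\xi'}(s)+B_{\xi\xi'}(-s)|\,ds\le C,\label{eq.even}
\end{gather}
where the last constant is again independent of the pair.
\end{lemma}

A \emph{chain} from $y$ to $x$ is a sequence $\gamma=(e_0,\dots,e_N)$ of consecutive segments from $y$ to $x$ whose $N\ge0$ junctions are vertices. The directions at the junctions are arbitrary. Let $\ell_j$ be the length of $e_j$, and $L_\gamma=\sum\ell_j$. Choose a parallel unit frame along each segment. Let $S_j=S_{\xi\xi'}$, where $\xi'$ and $\xi$ are the rays along $e_{j-1}$ and $e_j$ at the $j$-th junction.

For $\lambda$ in the sector
\[
\mathcal Z=\{\lambda\ne0:\ -\pi/4\le\arg\lambda\le7\pi/12\}
\]
we put $M_\ell(\sigma)=e^{i\lambda\ell\cosh\sigma}$ and
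\begin{equation}\label{eq.ugamma}
u_\gamma(\lambda)=\frac1{4\pi}\int_\Gamma M_{\ell_N}S_NM_{\ell_{N-1}}\cdots S_1M_{\ell_0}\,d\sigma=:e^{i\lambda L_\gamma}a_\gamma(\lambda).
\end{equation}
Here the last factor is a function and the other $M_\ell$ are multiplication operators. The result is holomorphic in $\lambda$. It defines a map from $\mathcal L_y$ to $\mathcal L_x$ which does not depend on the frames. For $N=0$ it equals $G(\lambda\ell_0)$ times parallel transport.

\begin{lemma}\label{lem.chain}
Let $\lambda\in\mathcal Z$. If $N\le1$, then $|a_\gamma(\lambda)|\le C(|\lambda|L_\gamma)^{-1/2}$. If $N\ge2$ and $|\lambda|\ge1$, then
\[
|a_\gamma(\lambda)|\le C^N|\lambda|^{-n_\gamma/2}(|\lambda|L_\gamma)^{-1/2},
\]
where $n_\gamma$ is the number of diffractive pairs among the junctions $2,\dots,N-1$. The constant $C$ depends only on $X$ and $\mathcal L$.
\end{lemma}

\begin{proof}
The amplitude $a_\gamma$ is obtained from \eqref{eq.ugamma} by replacing each $M_\ell$ with $m_\ell=e^{i\lambda\ell(\cosh\sigma-1)}$. Write $\tau=|\lambda|\ell$. By \eqref{eq.Gamma},
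\[
|m_\ell|\le e^{-c\tau(\cosh s-1)},\qquad |m_\ell'|\le C\tau|\sinh s|\,e^{-c\tau(\cosh s-1)} .
\]
Hence, for $1\le p\le\infty$,
\begin{equation}\label{eq.m}
\|m_\ell\|_p\le C\tau^{-1/(2p)},\qquad \|m'_\ell\|_\infty\le C(1+\tau)^{1/2},\qquad \|m_\ell'\|_2\le C(1+\tau)^{1/4}.
\end{equation}
We claim that, for all pairs and all $\ell>0$,
\begin{equation}\label{eq.Sm}
\|Sm_\ell\|_\infty\le C .
\end{equation}
For $\tau\le1$ this is the last inequality in \eqref{eq.Sb}. For $\tau\ge1$ it follows from $\|Sm_\ell\|_\infty^2\le C\|Sm_\ell\|_2\|Sm_\ell'\|_2$ and \eqref{eq.m}.

By transposition we may assume $\ell_0\le\ell_N$. The case $N=0$ follows from \eqref{eq.m}. For $N=1$ we use $|a_\gamma|\le C\|m_{\ell_1}\|_1\|S_1m_{\ell_0}\|_\infty$ and \eqref{eq.Sm}.

Now let $N\ge2$ and $|\lambda|\ge1$. Put
\[
h=\big(|\lambda|\max\{\ell_0,1\}\big)^{-1/2},\qquad
\|f\|_{(h)}=h^{-1/2}\|f\|_2+h^{1/2}\|f'\|_2 ,
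\]
so that $\|f\|_\infty\le C\|f\|_{(h)}$. By \eqref{eq.Sb}, each $S_j$ is bounded in this norm. For $1\le j\le N-1$ let $q_j=m_{\ell_j/2}$. Since $\ell_*\le\ell_j\le\ell^*$, we have $\|q_j'\|_\infty\le C/h$, so multiplication by $q_j$ is bounded as well. Thus the operators
\[
T_j=q_jS_jq_{j-1},\qquad 2\le j\le N-1,
\]
have norm at most $C$.

The pairs occurring in the $T_j$ join two segments between vertices, so they belong to a fixed finite set. If the $j$-th pair is diffractive, then \eqref{eq.Sd} and \eqref{eq.m} give
\[
\|T_jf\|_{(h)}\le C\|q_j\|_{(h)}\|q_{j-1}\|_2\|f\|_2
\le C|\lambda|^{-1/2}h^{-1/2}\|f\|_2\le C|\lambda|^{-1/2}\|f\|_{(h)} .
\]

Next we check that $g_0=q_1S_1m_{\ell_0}$ satisfies $\|g_0\|_{(h)}\le C$. If $\ell_0\ge1$, this holds because $\|m_{\ell_0}\|_{(h)}\le C$. If $\ell_0\le1$, then $h=|\lambda|^{-1/2}$ and, by \eqref{eq.Sm},
\[
\|g_0\|_2\le C\|q_1\|_2\le Ch^{1/2},\qquad
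\|g_0'\|_2\le C\|q_1'\|_2+C\|m'_{\ell_0}\|_2\le Ch^{-1/2}.
\]
Therefore $g=T_{N-1}\cdots T_2g_0$ satisfies $\|g\|_{(h)}\le C^N|\lambda|^{-n_\gamma/2}$.

Finally, $4\pi a_\gamma=\int_\Gamma m_{\ell_N}S_N(q_{N-1}g)\,d\sigma$. If $\ell_N\ge1$, this is bounded by
\[
C\|m_{\ell_N}\|_1\|S_N(q_{N-1}g)\|_\infty\le C(|\lambda|\ell_N)^{-1/2}\|g\|_{(h)} .
\]
If $\ell_N\le1$, it is bounded by
\[
C\|S_N^tm_{\ell_N}\|_\infty\|q_{N-1}\|_1\|g\|_\infty\le C|\lambda|^{-1/2}\|g\|_{(h)} .
\]
Since $L_\gamma\le CN\max\{\ell_N,1\}$, the lemma follows.
\end{proof}

By Lemma \ref{lem.geo}, there are at most $C^{N+1}$ chains from $y$ to $x$ with $N$ junctions. Moreover, among any $N_0+1$ consecutive junctions at least one is diffractive, so $n_\gamma\ge\lfloor (N-2)/(N_0+1)\rfloor$. Hence we can fix $\Lambda\ge1$ so large that
\begin{equation}\label{eq.sum}
|a_\gamma(\lambda)|\le c_\gamma(|\lambda|L_\gamma)^{-1/2}\quad(\lambda\in\mathcal Z,\ |\lambda|\ge\Lambda),\qquad \sum_\gamma c_\gamma\le C .
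\end{equation}
The sum runs over the chains from $y$ to $x$, and $C$ is independent of $x$ and $y$.

\subsection{The limiting absorption principle at high energy}

We now show that the series represents the resolvent.

\begin{proposition}\label{prop.high}
For $\lambda\in\mathcal Z$ with $\Im\lambda>0$ and $|\lambda|\ge\Lambda$, the kernel of $R(\lambda)$ is
\begin{equation}\label{eq.series}
R(\lambda)(x,y)=\sum_\gamma u_\gamma(\lambda).
\end{equation}
It extends continuously to real $\lambda\ge\Lambda$ and is bounded by $C\dist(x,y)^{-1/2}$. On $Y$ every chain has $N\le1$, and \eqref{eq.series} continues the kernel of $R_Y(\lambda)$ holomorphically to all of $\mathcal Z$.
\end{proposition}

\begin{proof}
The bound and the continuity follow from \eqref{eq.sum}, since $L_\gamma\ge\dist(x,y)$. By analytic continuation, it suffices to prove \eqref{eq.series} for $\lambda=i\kappa$ with $\kappa$ large. The same proof applies to each component of $Y$. Fix $y\in X^\circ$ and let $u(x)$ be the sum of the series. The points of $V\cup\{y\}$ will be called \emph{sources}.

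\emph{Step 1: amplitudes.} Let $v$ be a direction of arrival at a point $x\in X$. Let $f_v$ be the sum of the integrands in \eqref{eq.ugamma} over all chains from $y$ that arrive at $x$ in the direction $v$. Since $|M_{\ell_j}|\le e^{-\kappa\ell_*}$ for $1\le j\le N-1$, this sum converges in $L^2(\Gamma)$ for large $\kappa$. At each point only finitely many $f_v$ are nonzero. At a vertex, we write $f_{\xi'}$ for the amplitude arriving along the ray $\xi'$.

Follow the geodesic backwards from $(x,v)$ until it reaches a vertex, at distance $d$, which it leaves along the ray $\xi$. By definition,
\begin{equation}\label{eq.rec}
f_v=\sum_{d'}M_{d'}+M_d\sum_{\xi'}S_{\xi\xi'}f_{\xi'} .
\end{equation}
Here $d'$ runs over the positive distances at which this geodesic passes through $y$. The last term is absent if no vertex is reached.

\emph{Step 2: the wave emitted by one source.} Let $\xi$ be a ray at a source $p$. Consider a segment of length $\ell$ that leaves $p$ at a small angle $\phi>0$ from $\xi$. The chains ending with this segment contribute
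\[
\frac1{4\pi}\int_\Gamma M_\ell(\sigma)F(\sigma+i\phi)\,d\sigma
\]
to $u$. Here $F=1$ if $p=y$, while for a vertex
\[
F(w)=\sum_{\xi'}\int_\Gamma B_{\xi\xi'}(w-\tilde\sigma)f_{\xi'}(\tilde\sigma)\,d\tilde\sigma .
\]
The function $F$ is holomorphic in a strip $\{\sigma+i\phi:\sigma\in\Gamma,\ 0<\phi<\phi_0\}$ and bounded on its closed substrips. Its boundary value on $\Gamma$ is $F^+=1$ in the first case, and $F^+=\sum_{\xi'}\B^+_{\xi\xi'}f_{\xi'}$ in the $L^2$ sense in the second. Shifting the contour, we rewrite the contribution as
\begin{equation}\label{eq.cart}
\frac1{4\pi}\int_\Gamma e^{-\kappa(\ell\cos\phi\,\cosh\sigma-i\ell\sin\phi\,\sinh\sigma)}F^+(\sigma)\,d\sigma .
\end{equation}
For small $\phi<0$ the same formula holds with $\B^-$ in place of $\B^+$.

\emph{Step 3: the sum has no jumps.} Only finitely many directions at a source lead to a vertex. So the geodesics that leave a source slightly to the left of a given ray fill an immersed flat sector containing no vertex. The edge of this sector is the geometric geodesic that starts along the given ray and has $\vartheta_c=-\pi$ at every vertex. We call such a curve a $(+)$-geodesic. Sectors on the right are bounded by $(-)$-geodesics, which have $\vartheta_c=+\pi$ at every vertex.

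Fix $x_0\in X^\circ\setminus\{y\}$. The $(\pm)$-geodesics from the sources to $x_0$ arrive in finitely many directions $v$. Let $x$ be close to $x_0$ and off the lines through $x_0$ in these directions. By Lemma \ref{lem.geo}(i) and compactness, every segment from a source to $x$ lies in one of the above sectors, close to an edge that arrives at $x_0$. We group the segments according to the direction $v$ of this edge.

Fix $v$, and take positively oriented Euclidean coordinates $z$ centered at $x_0$ with $v=\partial_{z_1}$. Suppose that $z_2>0$ at $x$. Then only sectors on the left of their edge contain $x$. Trace the unique $(+)$-geodesic backwards from $(x_0,v)$, and let $d_1<d_2<\cdots<d_k$ be the distances at which it meets a source. The segments in the group of $v$ correspond exactly to these meetings, and the $i$-th one has
\[
(\ell\cos\phi,\ \ell\sin\phi)=(z_1+d_i,\ z_2).
\]
Use a frame that is parallel along the left side of this geodesic, so that $P_-=1$ at each of its vertices. Let $F_i^+$ be the function of Step 2 for the $i$-th meeting.

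Insert $S=\B^++P_-$ into \eqref{eq.rec}. The term $P_-$ selects the amplitude arriving at the vertex along the same $(+)$-geodesic, and to this amplitude we apply \eqref{eq.rec} again. After finitely many steps we find
\[
f_v=\sum_{i=1}^kM_{d_i}F_i^+ .
\]
By \eqref{eq.cart}, the group of $v$ therefore contributes
\[
\Pi_v(z)=\frac1{4\pi}\int_\Gamma e^{-\kappa(z_1\cosh\sigma-iz_2\sinh\sigma)}f_v(\sigma)\,d\sigma .
\]
If $z_2<0$, we use the $(-)$-geodesic and the second expression in \eqref{eq.plemelj}. This gives the \emph{same} function $\Pi_v$.

Since $|M_{d_i}|\le e^{-\kappa d_1\cosh s/2}$, the function $\Pi_v$ is smooth near $z=0$. It satisfies $(-\Delta+\kappa^2)\Pi_v=0$. Thus $u=\sum_v\Pi_v$ almost everywhere near $x_0$. For $x_0=y$ the same argument applies to all segments except the short one from $y$ to $x$, which contributes the free kernel. We conclude that $(H+\kappa^2)u=\delta_y$ in the sense of distributions on $X^\circ$.

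\emph{Step 4: uniqueness.} For $f\in C_0^\infty(X^\circ;\mathcal L)$, put
\[
w(x)=\int\sum_\gamma u_\gamma(i\kappa)f(y)\,dy-R(i\kappa)f(x).
\]
By \eqref{eq.sum} and Proposition \ref{prop.heat}, $w$ is bounded. By Step 3 it solves the homogeneous equation on $X^\circ$, so it is smooth there. For real $\chi\in C_0^\infty(X^\circ)$ we have
\[
\|\nabla(\chi w)\|_{L^2}^2+\kappa^2\|\chi w\|_{L^2}^2=\int|\nabla\chi|^2|w|^2 .
\]
Logarithmic cutoffs at the vertices and at infinity give $\chi\to1$ with $\|\nabla\chi\|_{L^2}\to0$. Hence $w=0$.
\end{proof}

\subsection{The limiting absorption principle at bounded energy}\label{ssec.low}

Put $\Lambda_1=4\Lambda$. For $0<\epsilon\le1$, let $X_\epsilon$ be $X$ with all lengths multiplied by $\epsilon$. The resolvent kernel of $X_\epsilon$ at $\zeta$ equals that of $X$ at $\epsilon\zeta$. So we can study all frequencies in $(0,\Lambda_1]$ by working near $\zeta=\pm\Lambda_1$, provided the estimates are uniform in $\epsilon$.

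In this subsection $H$, $R$ and $r$ refer to $X_\epsilon$, and all constants are independent of $\epsilon$. The region $\{r>1\}$ is the same subset of $Y$ for every $\epsilon$. Let $U_k=\{r\le k\}$. Let $\chi_k$ be a smooth function of $r$ that equals $1$ on $U_k$ and vanishes outside $U_{k+1}$.

The bound in Proposition \ref{prop.heat} is scale invariant, so $\|(H+1)^{-1}\|_{L^2\to L^\infty}\le C$. Suppose that $u$ lies locally in the domain of $H$, that $(H-\zeta^2)u=f$, and that $|\zeta|\le\Lambda_1+2$. Then, for $k\ge2$,
\begin{equation}\label{eq.loc}
\|\chi_ku\|_{L^\infty}+\|[H,\chi_k]u\|_{L^2}\le C_k\big(\|u\|_{L^2(U_{k+2})}+\|f\|_{L^2(U_{k+2})}\big).
\end{equation}
Indeed, the commutator is controlled by interior estimates in a fixed annulus, and
\[
(H+1)\chi_ku=\chi_kf+(1+\zeta^2)\chi_ku+[H,\chi_k]u .
\]

By Proposition \ref{prop.high} and the identity $R_Y(-\bar\zeta)=R_Y(\zeta)^*$, the kernel of $R_Y(\zeta)$ continues to the discs $|\zeta\mp\Lambda_1|\le2$. On $Y$ we have $|r(x)-r(y)|\le L_\gamma\le r(x)+r(y)$. So Lemma \ref{lem.chain} gives, in these discs,
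\begin{equation}\label{eq.cone}
|R_Y(\zeta)(x,y)|\le C|e^{i\zeta(r(x)+r(y))}|\dist(x,y)^{-1/2}\quad\text{if }\min\{r(x),r(y)\}\le8 .
\end{equation}

Finally, if $\Im\zeta>0$, $f\in L^2(U_8)$ and $u=R(\zeta)f$, then
\begin{equation}\label{eq.ext}
(1-\chi_4)u=R_Y(\zeta)g,\qquad g=(1-\chi_4)f-[H,\chi_4]u ,
\end{equation}
and $g$ is supported in $\{4\le r\le8\}$.

\begin{lemma}\label{lem.unif}
For $\zeta=\pm\Lambda_1+i\eta$ with $0<\eta\le1$, and $f\in L^2(U_8)$, we have
\[
\|R(\zeta)f\|_{L^2(U_6)}\le C\|f\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Suppose not. Then there are $\epsilon_j\to\epsilon_*\in[0,1]$, $\zeta_j=\pm\Lambda_1+i\eta_j$ with a fixed sign, and $u_j=R(\zeta_j)f_j$, such that
\[
\|u_j\|_{L^2(U_6)}=1,\qquad \|f_j\|_{L^2}\to0 .
\]
By \eqref{eq.loc}, \eqref{eq.cone} and \eqref{eq.ext}, the $u_j$ are uniformly bounded in $L^\infty$. It follows that
\begin{equation}\label{eq.flux}
2\Lambda_1\eta_j\|u_j\|_{L^2}^2=|\Im(f_j,u_j)|\to0 .
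\end{equation}
In particular $\eta_j\to0$.

By interior estimates, a subsequence converges in $L^2_{loc}$ to a solution $u$ of the homogeneous equation with energy $\Lambda_1^2$. This solution is defined on $X_{\epsilon_*}^\circ$ if $\epsilon_*>0$, and on $Y$ minus its tips if $\epsilon_*=0$.

For $r>8$, each angular Fourier component of $u_j$ in each end has the form $c_jK_\beta(-i\zeta_jr)$, where $K_\beta$ is a Macdonald function of fixed order $\beta\ge0$. Its asymptotics at infinity show that
\[
\eta_j\int_8^\infty|K_\beta(-i\zeta_jr)|^2\,r\,dr\to\frac{\pi}{4\Lambda_1}.
\]
So \eqref{eq.flux} forces $c_j\to0$. Thus $u=0$ for $r>8$, and $u=0$ everywhere by analyticity.

Small neighborhoods of the vertices have small area. If $\epsilon_*=0$, the same is true of $\{r\le\delta\}$ for small $\delta$ and large $j$. Since the $u_j$ are uniformly bounded, we obtain $\|u_j\|_{L^2(U_6)}\to0$. This is a contradiction.
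\end{proof}

\begin{lemma}\label{lem.cont}
There is $\delta>0$ such that, for $f\in L^2(U_8)$, the section $R(\zeta)f$ continues holomorphically to the discs $|\zeta\mp\Lambda_1|<\delta$. The continuation lies locally in the domain of $H$, solves $(H-\zeta^2)R(\zeta)f=f$, and satisfies
\begin{equation}\label{eq.far}
|R(\zeta)f(x)|\le C|e^{i\zeta r(x)}|(1+r(x))^{-1/2}\|f\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta_0=\pm\Lambda_1+i\delta$, with $\delta\le1$ to be chosen. Let $u_0=R(\zeta_0)f$, and let $g$ be the corresponding function in \eqref{eq.ext}. By Lemma \ref{lem.unif} and \eqref{eq.loc},
\[
\|\chi_4u_0\|_{L^\infty}+\|g\|_{L^2}\le C\|f\|_{L^2},
\]
uniformly in $\delta$. Define
\[
Q(\zeta)f=\chi_4u_0+(1-\chi_2)R_Y(\zeta)g .
\]
We have $(1-\chi_2)g=g$. Also $[H,\chi_2]R_Y(\zeta_0)g=0$, by \eqref{eq.ext}. A direct computation now gives $(H-\zeta^2)Q(\zeta)=I+W(\zeta)$, where
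\[
W(\zeta)f=(\zeta_0^2-\zeta^2)\chi_4u_0-[H,\chi_2]\big(R_Y(\zeta)-R_Y(\zeta_0)\big)g .
\]
By \eqref{eq.cone}, interior estimates and Cauchy's inequality, $W(\zeta)$ acts on $L^2(U_8)$ with norm at most $C_1|\zeta-\zeta_0|$ when $|\zeta\mp\Lambda_1|<1$. The constant $C_1\ge1$ does not depend on $\delta$.

Take $\delta=1/(4C_1)$. For $|\zeta\mp\Lambda_1|<\delta$ the Neumann series for $(I+W(\zeta))^{-1}$ converges, and
\[
R(\zeta)=Q(\zeta)(I+W(\zeta))^{-1}\quad\text{on }L^2(U_8)
\]
when $\Im\zeta>0$. The right-hand side is the required continuation. Estimate \eqref{eq.far} follows from \eqref{eq.cone} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Estimates for the spectral density}\label{sec.dens}

We return to the original surface $X$. For $\lambda>0$ put
\[
e(\lambda)=\frac1{\pi i}\big(R(\lambda)-R(-\lambda)\big)=\frac1{\pi i}\big(R(\lambda)-R(\lambda)^*\big),
\]
where $R(\pm\lambda)$ denote boundary values from the upper half plane. Define $e_Y(\lambda)$ in the same way.

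We say that a kernel $k(\lambda;x,y)$ is of \emph{free type} if, for almost every $(x,y)$,
\begin{equation}\label{eq.free}
k(\lambda;x,y)=\int e^{i\lambda\rho(\omega)}a(\lambda,\omega)\,d\mu(\omega),\qquad
|\partial_\lambda^na|\le C\lambda^{-n}(1+\lambda|\rho|)^{-1/2},
\end{equation}
for $n=0,1,2$. Here $\mu$ is a positive measure of mass at most $C$, and $\rho$ is real. The objects $\mu,\rho,a$ may depend on $(x,y)$, but $C$ may not. The class is stable under finite sums, and under multiplication by functions $b(\lambda;x,y)$ with $|\partial_\lambda^nb|\le C\lambda^{-n}$.

\begin{proposition}\label{prop.dens}
The spectrum of $H$ is absolutely continuous, and
\begin{equation}\label{eq.stone}
F(\sqrt H)(x,y)=\int_0^\infty F(\lambda)\,e(\lambda;x,y)\,\lambda\,d\lambda,\qquad F\in C_0^\infty(0,\infty).
\end{equation}
The kernel $e(\lambda;x,y)$ is of free type.
\end{proposition}

\begin{proof}
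\emph{Chains with at most one junction.} Consider a chain with $N=1$. For almost every $(x,y)$ its pair is diffractive. Take $\lambda=i\kappa$, and deform both copies of $\Gamma$ in \eqref{eq.ugamma} simultaneously to $\R$ through the curves $s+it\psi(s)$, $0\le t\le1$. No pole is crossed, because two distinct points of such a curve have different real parts. Now put
\[
\rho(s)=(\ell_0^2+\ell_1^2+2\ell_0\ell_1\cosh s)^{1/2}.
\]
We have $\ell_0\cosh\tilde s+\ell_1\cosh(\tilde s+s)=\rho(s)\cosh(\tilde s+s_0)$ for a real $s_0$ depending on $s$. Integrating in $\tilde s$, we get
\[
u_\gamma(\lambda)=\int_0^\infty G(\lambda\rho(s))\big(B_{\xi\xi'}(s)+B_{\xi\xi'}(-s)\big)\,ds .
\]
By continuation, this holds for real $\lambda>0$ as well.

By \eqref{eq.even} and Lemma \ref{lem.geo}, the chains with $N\le1$ therefore add up to $\int G(\lambda\rho)\,d\nu_{xy}(\rho)$, where $\nu_{xy}$ is a complex measure of uniformly bounded total variation. Formula \eqref{eq.B} shows that $B_{\xi'\xi}(s)=\overline{B_{\xi\xi'}(s)}$ for real $s$. Hence $\nu_{yx}=\overline{\nu_{xy}}$, and these chains contribute
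\[
\frac1{2\pi}\int J_0(\lambda\rho)\,d\nu_{xy}(\rho)
\]
to $e(\lambda;x,y)$. This is of free type, because $J_0(\tau)=\sum_\pm e^{\pm i\tau}b_\pm(\tau)$ with $|b^{(n)}_\pm(\tau)|\le C(1+\tau)^{-1/2-n}$. In particular, $e_Y$ is of free type on $(0,\infty)$.

\emph{High energy.} Let $\lambda\ge2\Lambda$ and $N\ge2$, so that $\lambda L_\gamma\ge\ell_*$. By \eqref{eq.sum} and Cauchy's inequality on the disc of radius $\lambda/2$ about $\lambda$,
\[
|\partial_\lambda^na_\gamma(\lambda)|\le Cc_\gamma\lambda^{-n}(1+\lambda L_\gamma)^{-1/2}.
\]
So these terms, and their adjoints, have the form \eqref{eq.free}, with mass $c_\gamma$ at $\rho=\pm L_\gamma$. By Proposition \ref{prop.high}, $e$ is of free type on $[2\Lambda,\infty)$.

\emph{Bounded energy.} We work on $X_\epsilon$, with the notation of Section \ref{ssec.low}. Let $\rho=r(x)+r(y)$. We claim that, for real $\zeta$ with $|\zeta-\Lambda_1|<\delta/2$,
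\begin{equation}\label{eq.low}
e(\zeta;x,y)=c(x,y)\,e_Y(\zeta;x,y)+\sum_\pm e^{\pm i\zeta\rho}b_\pm(\zeta;x,y),\qquad
|\partial_\zeta^nb_\pm|\le C(1+\rho)^{-1/2}.
\end{equation}
Here $0\le c\le1$, and $c=0$ unless both points lie in $\{r>1\}$.

For $f$ supported in $\{r\ge6\}$ and $\Im\zeta>0$, the resolvent identity gives
\begin{equation}\label{eq.glue}
R(\zeta)f=(1-\chi_2)R_Y(\zeta)f+R(\zeta)[H,\chi_2]R_Y(\zeta)f .
\end{equation}
If $r(y)\ge6$, then $[H,\chi_2]R_Y(\zeta)(\cdot,y)$ is supported in $U_3$. By \eqref{eq.cone} and interior estimates, its $L^2$ norm is at most $C|e^{i\zeta r(y)}|r(y)^{-1/2}$. Applying \eqref{eq.far}, we obtain
\[
R(\zeta)(x,y)=(1-\chi_2(x))R_Y(\zeta)(x,y)+e^{i\zeta\rho}b(\zeta;x,y),
\]
where $b$ is holomorphic in both discs $|\zeta\mp\Lambda_1|<\delta$ and $|b|\le C(1+\rho)^{-1/2}$. Cauchy's inequality now gives \eqref{eq.low} for $r(y)\ge6$. The case $r(y)<6\le r(x)$ follows because $e$ is Hermitian.

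It remains to treat $x,y\in U_6$. By Lemma \ref{lem.cont}, $D(\zeta)=R(\zeta)-R(-\zeta)$ is holomorphic for $|\zeta-\Lambda_1|<\delta$, and it is bounded from $L^2(U_8)$ to $L^\infty(U_8)$. The identity $D(\zeta)^*=-D(\bar\zeta)$ holds for real $\zeta$, hence in the whole disc. So $D(\zeta)$ is also bounded from $L^1(U_8)$ to $L^2(U_8)$. Since $D(\zeta)f$ solves the homogeneous equation, \eqref{eq.loc} shows that $D(\zeta)$ is bounded from $L^1(U_8)$ to $L^\infty(U_6)$. Thus its kernel is bounded and holomorphic on $U_6\times U_6$. There $\rho\le12$, and \eqref{eq.low} holds with $c=0$.

We now undo the scaling. The product $\zeta\rho$ becomes $\lambda(r(x)+r(y))$, where $r$ is the function on $X$, so the phases in \eqref{eq.low} are the same for every $\epsilon$. Cover $(0,\Lambda_1]$ by the intervals $\epsilon(\Lambda_1-\delta/2,\Lambda_1+\delta/2)$, with $\epsilon$ running through a geometric sequence. Take a subordinate partition of unity whose $n$-th derivatives are $O(\lambda^{-n})$, and sum \eqref{eq.low}. The terms containing $e_Y$ add up to $e_Y$ times a function $b$ with $|\partial_\lambda^nb|\le C\lambda^{-n}$. The others add up to two terms of the form \eqref{eq.free}. Hence $e$ is of free type on $(0,\Lambda_1]$, and a cutoff joins the two ranges.

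Finally, let $f\in C_0^\infty(X^\circ;\mathcal L)$. By Proposition \ref{prop.high}, Lemma \ref{lem.cont} and \eqref{eq.glue}, the function $(R(\lambda)f,f)$ is continuous up to $\R\setminus\{0\}$. Since $0$ is not an eigenvalue, the spectrum is absolutely continuous, and \eqref{eq.stone} is Stone's formula.
\end{proof}

\section{Proof of Theorem \ref{th.3}}

Let $\Phi(\lambda)$ be one of the functions $\lambda^2$, $\lambda$, $\sqrt{1+\lambda^2}$. By Proposition \ref{prop.dens}, the kernel of $e^{it\Phi(\sqrt H)}\varphi_j(\sqrt H)$ is the integral, against a measure of bounded mass, of
\[
I_j=\int_0^\infty e^{it\Phi(\lambda)+i\lambda\rho}\varphi_j(\lambda)a(\lambda)\,\lambda\,d\lambda ,
\]
with $a$ as in \eqref{eq.free}. Put $\tau_j=2^j|t|\Phi'(2^j)$. On the support of $\varphi_j$, the function $\Phi'$ is comparable to $\Phi'(2^j)$, and $|\Phi^{(n)}|\le C2^{(1-n)j}\Phi'(2^j)$ for $n=2,3$.

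Fix a large constant $C_0$. If $2^j|\rho|\notin[\tau_j/C_0,C_0\tau_j]$, the derivative of the phase has modulus at least $c2^{-j}\tau_j$. Two integrations by parts give
\begin{equation}\label{eq.ns}
|I_j|\le C2^{2j}(1+\tau_j)^{-2}.
\end{equation}
Otherwise the amplitude $a$ carries a factor $(1+\tau_j)^{-1/2}$, and van der Corput's lemma gives
\begin{equation}\label{eq.st}
|I_j|\le C2^{2j}(1+\tau_j)^{-1/2}\min\big\{1,\ (2^{2j}|t|\Phi''(2^j))^{-1/2}\big\}.
\end{equation}
The minimum is understood to be $1$ when $\Phi''=0$.

For $\Phi=\lambda$ we have $\tau_j=2^j|t|$, and \eqref{eq.W} follows.

For $\Phi=\sqrt{1+\lambda^2}$ we have $\tau_j=2^{2j}|t|(1+2^{2j})^{-1/2}$ and $\Phi''(2^j)=(1+2^{2j})^{-3/2}$. Both bounds are then at most $C(1+2^{2j})|t|^{-1}$, which proves \eqref{eq.KG}.

For $\Phi=\lambda^2$ we have $\tau_j=2^{2j+1}|t|$. The bounds \eqref{eq.ns} have sum at most $C|t|^{-1}$. The second case requires $2^j\approx|\rho|/|t|$. For a given $\rho$ this happens for a bounded number of indices, and each of them contributes at most $C|t|^{-1}$ by \eqref{eq.st}. Hence $\sum_j|I_j|\le C|t|^{-1}$. Since $\sum_j\varphi_j(\sqrt H)=I$ strongly on $L^2$, we obtain \eqref{eq.S}. \qed

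\begin{remark}\label{rem.trap}
Suppose instead that $X^\circ$ contains a closed geodesic of length $L$. It lies in a flat cylinder with coordinates $(s,z)$, $s\in\R/L\Z$. Let $v(t,s)$ solve the Schr\"odinger equation on the circle with the induced holonomy, and let $\chi(z)$ be a fixed cutoff. Duhamel's formula gives
\[
\|e^{-itH}(v(0)\chi)-v(t)\chi\|_{L^2}\le C|t|\,\|v(0)\chi\|_{L^2}.
\]
Take $t=L^2/(2\pi q)$, with $q$ a large fixed integer. Up to a translation and a constant, the multiplier of the flow on the circle is $e^{-2\pi ik^2/q}$, which has period $q$ in $k$. Hence $\|v(t)\|_{L^1}\le q\|v(0)\|_{L^1}$. On the other hand,
\[
|(e^{-itH}(v(0)\chi),\,v(t)\chi)|\ge\tfrac12\|v(0)\chi\|_{L^2}^2 .
\]
Letting $v(0)$ concentrate at a point with $\|v(0)\|_{L^1}=1$, we see that $e^{-itH}$ is not bounded from $L^1$ to $L^\infty$.
\end{remark}

\section{Proof of Theorems \ref{th.1} and \ref{th.2}}\label{sec.appl}

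For Theorem \ref{th.1}, take $X=\R^2$ and regard $p_1,\dots,p_m$ as vertices of angle $2\pi$. Away from these points $A$ is closed, so $\nabla+iA$ is a flat connection. The geometric geodesics are pieces of straight lines. Hence $X$ is non-trapping, and Theorem \ref{th.3} applies.

For Theorem \ref{th.2}, let $X$ be the double of $\overline\Omega$, obtained by gluing two copies along the sides. It is an oriented flat surface with two planar ends. A corner of $\Omega$ of angle $\theta$ becomes a vertex of angle $2\theta$, and each pole in $\Omega$ gives two vertices of angle $2\pi$. The folding map $X\to\overline\Omega$ takes geometric geodesics to billiard trajectories, so $X$ is non-trapping.

Let $\mathcal L$ be the pull-back, under the folding map, of the flat bundle defined by $\nabla+iA$. The reflection that exchanges the two copies lifts to $\mathcal L$ and commutes with $H$. Corners have zero capacity. So the restrictions of $H$ to odd and to even sections are the Dirichlet and Neumann operators on $\Omega$, as in \cite{BMW}. Odd or even extension doubles the $L^1$ norm, and the three estimates follow from Theorem \ref{th.3}. \qed

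\medskip

We also verify the example given in the introduction. Suppose that the obstacle is star-shaped with respect to the origin. Then $x\cdot n\ge0$ on every side, where $n$ is the normal pointing into $\Omega$. A reflection adds a nonnegative multiple of $n$ to the velocity $\dot x$, so it does not decrease $x\cdot\dot x$. The same holds at a corner, by passing to the limit. Between reflections, $x\cdot\dot x$ grows at unit rate. Hence a trajectory contained in $\{|x|\le R\}$ has length at most $2R$.

\appendix
\section{The diffraction operators}\label{app}

We prove Lemma \ref{lem.S}, writing $B=B_{\xi\xi'}$. Number the arcs so that $\vartheta_c=\vartheta+k\Theta$ and $P_c=Pe^{-2\pi i\alpha k}$, with $k\in\Z$ and $0\le\alpha<1$. With $\beta=2\pi/\Theta$, we have
\[
B(w)=\frac P{2\pi i}\big(\Psi(w+i\vartheta+i\pi)-\Psi(w+i\vartheta-i\pi)\big),\qquad
\Psi(w)=\frac{\beta e^{\alpha\beta w}}{e^{\beta w}-1}.
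\]
Indeed, both sides have the same poles and residues. Both are multiplied by $e^{2\pi i\alpha}$ under $w\mapsto w+i\Theta$, and both tend to zero as $|\Re w|\to\infty$. Liouville's theorem gives the identity.

It follows that, in the strip $|\Im w|\le\pi$ and uniformly in the pair,
\begin{equation}\label{eq.poles}
B(w)=\mathbf 1_{|\Re w|<1}\sum_k\frac{b_k}{w+i\varepsilon_k}+O(e^{-c|\Re w|}).
\end{equation}
The sum has a bounded number of terms, the $b_k$ are bounded, and the $\varepsilon_k$ are those numbers $\vartheta_c\pm\pi$ that lie in $[-2\pi,2\pi]$. When $\alpha=0$, the limits of the two terms $\Psi$ as $\Re w\to-\infty$ cancel. The function $B(-w)$ has the same form, so the argument below also covers the transposes.

Suppose first that the pair is diffractive, so that every $\varepsilon_k\ne0$. Estimate \eqref{eq.even} follows from \eqref{eq.poles} and
\[
\frac1{s+i\varepsilon}+\frac1{-s+i\varepsilon}=\frac{-2i\varepsilon}{s^2+\varepsilon^2}.
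\]
Since $\psi$ is Lipschitz, $|\sigma(s)-\sigma(\tilde s)+i\varepsilon|\ge c(|s-\tilde s|+|\varepsilon|)$. Thus $B$ and $B'$ are bounded on $\Gamma-\Gamma$, with a bound depending on the pair. This gives \eqref{eq.Sd}.

Using also the bound on $\psi''$, we find for $|s-\tilde s|<1$ that
\[
\frac{\dot\sigma(\tilde s)}{\sigma(s)-\sigma(\tilde s)+i\varepsilon}
=\frac{\mathbf 1_{|s-\tilde s|>|\varepsilon|}}{s-\tilde s}+O\Big(1+\frac{|\varepsilon|}{\varepsilon^2+|s-\tilde s|^2}\Big).
\]
So $S$ is a bounded combination of convolutions with $s^{-1}\mathbf 1_{|\varepsilon_k|<|s|<1}$, plus an operator whose kernel is uniformly integrable in each variable. These truncated Hilbert transforms are uniformly bounded on $L^2$. Because their kernels are odd, they are also uniformly bounded from $W^{1,\infty}$ to $L^\infty$. This proves the two inequalities in \eqref{eq.Sb}. The identity $(Sf)'=Sf'$ is an integration by parts along $\Gamma$.

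Now take an arbitrary pair. Rotating $\xi$ by a small angle $\phi\ne0$ makes it diffractive, so the bounds just proved hold uniformly in $\phi$. By \eqref{eq.B}, the residue of $B$ at $0$ is $(P_--P_+)/(2\pi i)$. For $f\in C_0^\infty(\Gamma)$, the Plemelj formula shows that the limits $\B^\pm f$ exist pointwise and that
\[
\B^+f-\B^-f=-2\pi i\,(\operatorname{Res}_{0}B)\,f=(P_+-P_-)f .
\]
The convergence is dominated by $Ce^{-c|s|}$, so it also holds in $L^2$. By the uniform bound it extends to all $f\in L^2$. This proves \eqref{eq.plemelj}, and the properties \eqref{eq.Sb} pass to the limit. \qed

\end{document}
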